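\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oh}{\widehat O}

\title{Summing and Counting Distances in Minor-Free Graphs\\ in $n^{3/2+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Wiener index} of a graph is the sum of its pairwise distances. On $K_h$-minor-free graphs, the published subquadratic algorithms for it require unit edge lengths, and their exponents tend to $2$ as $h$ grows. We show that, for every fixed $h$, it can be computed in $n^{3/2+o(1)}$ expected time, even in directed graphs with non-negative real lengths.

The same bound holds for the inverse geodesic length, all closeness and harmonic centralities, the number of pairs within a given distance, and the selection of a distance of given rank. These results follow from one construction, which writes the distance matrix as a signed sum of additive blocks of total size $n^{3/2+o(1)}$.
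\end{abstract}

\section{Introduction}

The \emph{Wiener index} \cite{Wiener} of a graph is the sum of the distances between its vertices. The \emph{inverse geodesic length} is the sum of their reciprocals. Restricting these sums to a single source gives, after normalization, the closeness and harmonic centralities. On a sparse graph, all of them can be found in roughly quadratic time by searching from every vertex. Roditty and Vassilevska Williams \cite{RV} showed that, under the Strong Exponential Time Hypothesis, $O(n^{2-\varepsilon})$ time does not suffice to decide whether a sparse graph has diameter $2$. The Wiener index decides this, so faster algorithms need further structure.

For planar graphs, Cabello \cite{Cab19} computed the Wiener index and the diameter in $\widetilde O(n^{11/6})$ time, and counted the pairs within a given distance in $\widetilde O(n^{15/8})$ time. Gawrychowski et al.\ \cite{GKMSW} lowered the first bound to $\widetilde O(n^{5/3})$, and Cabello \cite{Cab22} obtained $\widetilde O(n^{9/5})$ for the inverse geodesic length. Faster algorithms for planar diameter have appeared recently \cite{FMW,ZP}.

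For $K_h$-minor-free graphs, Ducoffe et al.\ \cite{DHV} used VC-dimension to compute the unweighted diameter in truly subquadratic time. Le and Wulff-Nilsen \cite{LW} computed the Wiener index of unweighted undirected graphs in $\widetilde O(n^{2-1/(3h-1)})$ time. Karczmarz and Zheng \cite{KZ} obtained $\widetilde O(n^{2-1/(3h-2)})$ for unweighted digraphs. Chan et al.\ \cite{CCGKLZ} improved the bound for diameter, and Zheng \cite{Zheng} handled real lengths for diameter and eccentricities. Kluk et al.\ \cite{KPPS} found the unweighted diameter in $O(n^{2-1/25})$ time on every fixed surface. They also obtained a fixed exponent for some larger classes, but left the general minor-free case open.

This leaves two questions about the Wiener index of minor-free graphs: whether the exponent can be made independent of $h$, and whether real lengths can be allowed. We answer both. Throughout, $G$ is a digraph with $n$ vertices and non-negative real arc lengths, whose underlying graph is $K_h$-minor-free for a fixed $h$. Our algorithms are randomized, and their output is always correct.

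\begin{theorem}\label{thm:sum}
In $n^{3/2+o(1)}$ expected time, one can compute $\sum_x d_G(s,x)$ and $\sum_x 1/d_G(s,x)$ for every vertex $s$, where $x$ ranges over the vertices with $0<d_G(s,x)<\infty$. In particular, this gives the Wiener index and the inverse geodesic length of $G$.
\end{theorem}

\begin{theorem}\label{thm:count}
Suppose a radius $\rho_s$ and a rank $i_s$ are given for each vertex $s$. In $n^{3/2+o(1)}$ expected time, one can compute, for every $s$, the number of vertices $x$ with $d_G(s,x)\le\rho_s$ and the $i_s$-th smallest distance from $s$. In the same time, one can select a distance of given rank among all pairs.
\end{theorem}

\noindent
Theorem~\ref{thm:count} includes the eccentricities and the diameter. For counting and for the inverse geodesic length, the exponent $3/2$ is also smaller than the planar exponents quoted above.

Both theorems are derived from a compressed form of the distance matrix. A \emph{block} is a rectangle $S\times X$ with integer coefficients $c(s)$ for $s\in S$. Its \emph{size} is $|S|+|X|$.

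\begin{definition}[Distance decomposition]
Let $d$ be a real function on the ordered pairs of distinct elements of a set $T$. A \emph{decomposition} of $d$ is a list of blocks $S\times X$, with $S$ and $X$ disjoint subsets of $T$ and with \emph{offsets} $\alpha:S\to\mathbb R$ and $\beta:X\to\mathbb R$, such that
\begin{equation}\label{eq:decomp}
 g(d(s,x))=\sum_{\text{blocks containing }(s,x)}c(s)\,g(\alpha(s)+\beta(x))
\end{equation}
for all $s\ne x$ and every function $g:\mathbb R\to\mathbb R$.
\end{definition}

\begin{theorem}\label{thm:main}
If $G$ is strongly connected, then a decomposition of $d_G$ of total size $n^{3/2+o(1)}$ can be computed in $n^{3/2+o(1)}$ expected time.
\end{theorem}

Cabello and Knauer \cite{CK} observed that the pairs whose best route crosses a separator at a given vertex are described by an orthogonal range query. The query has one dimension for each competing separator vertex, so its cost is exponential in the size of the separator. Our separators have about $\sqrt n$ vertices.

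We order the separator at random and subtract the pairs for which the given vertex loses, according to the first competitor that beats it. Voronoi cells are connected, so the excluded minor and the sampling method of Clarkson and Shor \cite{CS} leave few possible first competitors for each source. The same is true for each target, and a pair needs attention only when a competitor is on \emph{both} lists. We treat the most popular competitors directly, using the degree reduction from Smolensky's proof of the Sauer--Shelah lemma \cite{Smolensky}. Every other competitor leads to a much smaller subproblem, so the inclusion--exclusion stops at depth $O(\sqrt{\log n})$. The same procedure is used to discover the lists, one sample size at a time.

Section~\ref{sec:networks} carries this out for graphs of bounded degree, without using an embedding. Section~\ref{sec:general} removes the degree bound, using the algorithm of Hajiaghayi and JafariRaviz \cite{HJ} for the Robertson--Seymour decomposition, and then proves the three theorems.

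\section{Preliminaries}

Neighbourhoods, connectivity and minors refer to the underlying undirected graph. For a vertex set $Q$, we write $N(Q)$ for its neighbours outside $Q$, and $N[Q]=Q\cup N(Q)$. We write $[\,\cdot\,]$ for the indicator of a condition, and $\Oh(f)$ for $f\cdot n^{o(1)}$. Constants may depend on the excluded minor and, in Section~\ref{sec:networks}, on the maximum degree.

We use the fact that a $K_h$-minor-free graph with $j$ vertices has $O(j)$ edges \cite{Mader}, together with the separator theorem.

\begin{lemma}[Alon, Seymour and Thomas \cite{AST}]\label{lem:sep}
In a $K_h$-minor-free graph with $n$ vertices, one can find in $O(n^{3/2})$ time a non-empty set of $O(\sqrt n)$ vertices whose deletion leaves components with at most $2n/3$ vertices each.
\end{lemma}

Applying this recursively to a connected graph gives its \emph{separator tree}. Each node is a connected vertex set $Q$ with a separator $Y_Q$, and its children are the components induced by $Q\setminus Y_Q$. The tree has depth $O(\log n)$, and nodes of equal depth are disjoint. The separators of the proper ancestors of $Q$ have $O(\sqrt n)$ vertices in total, and they cover $N(Q)$.

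Call two vertex sets \emph{close} if a path with at most two edges joins them.

\begin{lemma}\label{lem:close}
Let $H$ be $K_h$-minor-free with maximum degree $\Delta$. There is a positive integer $\delta=\delta(h,\Delta)$ such that, among any $j$ disjoint connected vertex sets of $H$, at most $\delta j$ pairs are close.
\end{lemma}

\begin{proof}
Keep each set with probability $1/2$. Each vertex outside the kept sets picks a random neighbour and joins the kept set containing that neighbour, if there is one. The enlarged sets are disjoint and connected, so $O(j)$ pairs of them are adjacent. A close pair is kept and becomes adjacent with probability at least $1/(8\Delta)$.
\end{proof}

A \emph{comparison} is a condition on pairs $(s,x)$ of the form $a(s)<a'(x)$ or $a(s)\le a'(x)$. The next lemma is Bentley's divide-and-conquer method \cite{Bentley}.

\begin{lemma}\label{lem:bentley}
Let $|S|,|X|\le n$. The pairs in $S\times X$ that satisfy $j$ given comparisons can be partitioned into rectangles in $(|S|+|X|)(\log n)^{O(j)}$ time. This also bounds the total size of the rectangles.
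\end{lemma}

\begin{proof}
For one comparison, sort $S$ and $X$ together so that $(s,x)$ satisfies it exactly when $s$ precedes $x$. Output the product of the $S$-elements in the first half and the $X$-elements in the second half, and recurse on both halves. Apply the remaining comparisons to each rectangle produced.
\end{proof}

A list of blocks \emph{represents} a function $\Phi$ if $\Phi(s,x)$ is always the sum of $c(s)$ over the blocks containing $(s,x)$. From a representation we can read all row and column sums of $\Phi$ in linear time. By Lemma~\ref{lem:bentley}, we can also multiply $\Phi$ by the indicators of $j$ comparisons, at the cost of a factor $(\log n)^{O(j)}$.

\subsection{Model of computation}

We use a real RAM with random bits. To construct a decomposition, we only add, subtract and compare lengths. Its coefficients have $n^{o(1)}$ bits, so charging for their arithmetic bit by bit does not change our bounds. Real numbers are multiplied and divided only in the proof of Theorem~\ref{thm:sum}.

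\section{Networks of bounded degree}\label{sec:networks}

A \emph{network} consists of a connected graph $H$ and a set $T$ of \emph{terminals}. The graph has bounded degree, excludes a fixed minor, and has a finite non-negative length for each direction of each edge. Each terminal has a \emph{home} $y\in V(H)$, and arcs of finite non-negative length to and from every vertex of $N[y]$. Any number of terminals may share a home. A path may start or end at a terminal, but may not pass through one. We write $d$ for the resulting distance, and call both vertices and terminals \emph{points}. In this section, $n=|V(H)|+|T|$.

\begin{theorem}\label{thm:network}
A decomposition of the distances between the terminals of a network, of total size $\Oh(n^{3/2})$, can be computed in $\Oh(n^{3/2})$ expected time.
\end{theorem}

We assume that $n$ is large, take $\delta$ from Lemma~\ref{lem:close}, and set
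\[
 K=2^{\lceil\sqrt{\log n}\,\rceil},\qquad
 J=3\lceil\sqrt{\log n}\,\rceil,\qquad
 k=\lceil\log^2 n\rceil .
\]
Thus $K^J\ge n^3$, while $K^{O(1)}$ and $(\log n)^{O(J)}$ are $n^{o(1)}$.

\subsection{Shortest path trees}

To choose between paths of equal length in $H$, give each arc a random secondary length from $\{1,\dots,n^4\}$. By the isolation lemma \cite{MVV}, shortest paths between vertices are then unique with probability $1-O(1/n)$. We assume this for now.

Build the separator tree of $H$. For a node $Q$ and a vertex $r\in Q$, take the union of the shortest paths from $r$ to $N[Q]$, and suppress every vertex outside $N[Q]$ that has one child. We call the result the \emph{out-tree} of $r$ at $Q$. It has bounded degree and $O(|Q|)$ vertices. The \emph{in-tree} is defined in the same way, using paths to $r$.

\begin{lemma}\label{lem:trees}
In $\Oh(n^{3/2})$ time, one can compute, for every node $Q$ and every $r\in N[Y_Q]\cap Q$, the distances in both directions between $r$ and $N[Q]$, and both trees of $r$ at $Q$.
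\end{lemma}

\begin{proof}
We work downwards and prepare each finished tree for lowest common ancestor queries. The subtree spanned by its root and any $j$ vertices, with other one-child vertices suppressed, can then be extracted in $O(j\log n)$ time. Each $u\in N(Q)$ lies in the separator of an ancestor $Q'$, and $N[Q]\subseteq N[Q']$. Hence the distances and trees already computed for $u$ cover $N[Q]$.

By symmetry, it suffices to consider paths from $r$. We know $d(r,u)$ for $u\in N(Q)$. Dijkstra's algorithm on $H[N[Q]]$, with these initial labels and label $0$ at $r$, gives the other distances.

For $v\in N[Q]\setminus\{r\}$, let $\mathrm{pred}(v)$ be the last vertex of $N[Q]$ before $v$ on the path from $r$. If $v\in Q$, Dijkstra's algorithm finds it. If $v\in N(Q)$, extract from the in-tree of $v$ the part spanned by $N[Q]$. One traversal of this part gives $\mathrm{pred}(v)$ for all $r$ at once.

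If $\mathrm{pred}(v)\in Q$, the path from $\mathrm{pred}(v)$ to $v$ is an edge. For each $u\in N(Q)$, extract from the out-tree of $u$ the paths to $\{v:\mathrm{pred}(v)=u\}$. Since shortest paths are unique, these edges and subtrees together form the out-tree of $r$. The work at $Q$ is $\Oh(|Q|\sqrt n)$, and summing over the nodes gives the bound.
\end{proof}

A tree of bounded degree with $j$ vertices can be cut greedily, from the leaves upwards, into $O(K)$ subtrees with at most $\max(1,j/K)$ vertices each. We do this recursively in every tree from Lemma~\ref{lem:trees}, and call the subtrees \emph{pieces}. They form a hierarchy of depth $O(\sqrt{\log n})$ that ends in single vertices. We number the vertices of each tree so that every piece is an interval. Once their suppressed vertices are restored, disjoint pieces of one tree are disjoint connected subgraphs of $H$.

\subsection{Comparing sites}

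Fix a node $Q$. Its \emph{sites} are the vertices of $N[Y_Q]\cup N(Q)$, and there are $b=O(\sqrt n)$ of them. Each site has distances and trees covering $N[Q]$. Let $S$ and $X$ be disjoint copies of the set of terminals with home in $Q$, called the \emph{sources} and the \emph{targets}. We skip $Q$ if these sets are empty.

For points $s$ and $x$, a site $p$ \emph{beats} a site $q$ at $(s,x)$ if
\[
 d(s,p)+d(p,x)<d(s,q)+d(q,x),
\]
with equality resolved by a fixed numbering of $V(H)$. This orders the sites at each pair. For fixed $p$ and $q$, it is a comparison between $d(s,p)-d(s,q)$ and $d(q,x)-d(p,x)$. We need to solve the following problem.

\begin{center}
\fbox{\parbox{0.93\textwidth}{\textsc{BestSite}\smallskip\\
\textbf{Input:} A node $Q$, with the distances, trees and pieces of its sites.\\
\textbf{Task:} For each site $r$, represent $[r\text{ beats every other site}]$ on $S\times X$.}}
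\end{center}

We state our structural results for a fixed source $s$. Reversing all arcs gives the corresponding results for a fixed target.

Suppose a vertex $y$ lies on a shortest path from $p$ to a point $x$. Then $d(p,x)=d(p,y)+d(y,x)$ and $d(q,x)\le d(q,y)+d(y,x)$. Therefore
\begin{equation}\label{eq:mono}
 p\text{ beats }q\text{ at }(s,x)\quad\Longrightarrow\quad p\text{ beats }q\text{ at }(s,y).
\end{equation}
Given a set $U$ of sites, the \emph{cell} of $p\in U$ is the set of vertices $y$ such that $p$ is the best site of $U$ at $(s,y)$. The cells partition $V(H)$. By \eqref{eq:mono}, each non-empty cell is connected.

\begin{lemma}\label{lem:pairs}
Fix a source $s$ and a set $U$ of sites. At most $(\delta+1)|U|$ pairs of sites occur as the best two of $U$ at $(s,x)$ for some target $x$. Moreover, $O(k|U|)$ pairs occur together among the best $k$.
\end{lemma}

\begin{proof}
Suppose $p$ is first and $q$ is second at $(s,x)$. By \eqref{eq:mono}, the vertices of a shortest path from $p$ to $x$ lie in the cell of $p$. Those of a shortest path from $q$ to $x$ lie in the cells of $p$ and $q$. Both paths reach the closed neighbourhood of the home of $x$. Hence either the vertex $q$ lies in the cell of $p$, or the two cells are close. The first case accounts for at most $|U|$ pairs, and the second for at most $\delta|U|$.

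For the second claim, sample each site of $U$ with probability $1/k$. A pair among the best $k$ at $(s,x)$ becomes the best two of the sample with probability at least $k^{-2}(1-1/k)^{k-2}\ge 1/(ek^2)$. By the first claim, the expected number of pairs for which this happens is at most $(\delta+1)|U|/k$.
\end{proof}

This lets us handle a set of competitors at a cost polynomial in its size.

\begin{lemma}\label{lem:few}
Let $r$ be a site, let $\Pi$ be a set of other sites, and let $S'\subseteq S$ and $X'\subseteq X$. We can represent $[r\text{ beats every site of }\Pi]$ on $S'\times X'$ in $(|S'|+|X'|)(|\Pi|+\log n)^{O(1)}$ time.
\end{lemma}

\begin{proof}
Write $y_q=[r\text{ beats }q]$ and $y_D=\prod_{q\in D}y_q$. Let $\gamma=2\delta+4$, so that $\binom\gamma2>(\delta+1)\gamma$. Consider a source $s$ and a set $D\subseteq\Pi$ of size $\gamma$. By Lemma~\ref{lem:pairs}, some $p,q\in D$ are never the best two of $D$. Thus $(1-y_p)(1-y_q)\,y_{D\setminus\{p,q\}}$ vanishes on $\{s\}\times X'$, and on this row
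\begin{equation}\label{eq:reduce}
 y_D=y_{D\setminus\{p\}}+y_{D\setminus\{q\}}-y_{D\setminus\{p,q\}}.
\end{equation}
To find such an identity for every $s$ and $D$, apply Lemma~\ref{lem:bentley} to each product $(1-y_p)(1-y_q)\,y_{D\setminus\{p,q\}}$, and record the sources that occur in no non-empty rectangle.

For each $s$, multiply the variables of $\Pi$ together one at a time. Whenever a monomial reaches degree $\gamma$, replace it using \eqref{eq:reduce}. This gives
\[
 y_\Pi(s,x)=\sum_{D\subseteq\Pi,\ |D|<\gamma}c_D(s)\,y_D(s,x),
\]
with integer coefficients of absolute value at most $3^{|\Pi|}$. Partition the support of each $y_D$ by Lemma~\ref{lem:bentley}, and give its rectangles the coefficients $c_D$.
\end{proof}

\subsection{Links and inclusion--exclusion}

Put the sites in a uniformly random order and identify them with their positions $1,\dots,b$. The rule for resolving equality stays as before. Let $R_t=\{1,\dots,t\}$. A \emph{level} is a power of two $t<b$, including $t=1$. For $q\ge2$, let $t(q)$ be the level with $t(q)<q\le2t(q)$, and let $t(1)=0$.

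\begin{definition}[Links]
Sites $q<p$ are \emph{linked} for a source $s$ if, for some target $x$, both beat every site of $R_{t(q)}$ at $(s,x)$. Links for a target are defined symmetrically. For $v\in S\cup X$, a \emph{clique of $v$} is a set of sites that are pairwise linked for $v$.
\end{definition}

The \emph{groups} of level $t$ are the sets of sites with positions in
\[
 (t,2t]\cup(jt,(j+1)t],\qquad 1\le j<b/t.
\]
For such a group $B$, let $\Lambda(s,B)$ be the graph on $B$ that joins two sites if both beat every site of $R_t$ at $(s,x)$ for some target $x$. Define $\Lambda(x,B)$ symmetrically. The links with smaller end in $(t,2t]$ are exactly the edges of these graphs that have an end in $(t,2t]$. Site $1$ is linked to all other sites.

Call the order \emph{good} if, for every level $t$, every group $B$ of that level and every pair of points, at most $k$ sites of $B$ beat all of $R_t$. Since $|B|\le2t$, the best $k+1$ sites of $R_t\cup B$ all lie in $B$ with probability at most $(2/3)^{k+1}$. Hence the order is good except with probability $2^{-\Omega(\log^2n)}$.

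We measure our work by
\[
 W=\sum_{v\in S\cup X}\ \sum_{\substack{\tau\text{ a clique of }v\\ 1\le|\tau|\le J+2}}\frac b{\max\tau}.
\]

\begin{lemma}\label{lem:cliques}
We have $\mathbb E[W]=\Oh(b|S|)$. Suppose the order is good and the graphs $\Lambda(v,B)$ are known for all levels below $t$. Then, in $\Oh(W)$ total time, we can list for every $v$ its cliques of size at most $J+2$ that have at most one site outside $R_t$.
\end{lemma}

\begin{proof}
Fix $v$, and suppose the order is good. Each edge of $\Lambda(v,B)$ joins two of the best $k$ sites of $B$ at some pair. By Lemma~\ref{lem:pairs}, every subgraph has average degree $O(k)$. Repeatedly removing a vertex of minimum degree therefore orients $\Lambda(v,B)$ with out-degree $O(k)$. Orient each link as in one such graph, and orient the links at site $1$ away from it. A site $u$ belongs to at most $2b/u$ groups of level $t(u)$, and to one group of each lower level. Its out-degree is thus $O((b/u)k\log n)$.

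For a clique $\sigma$, let $U(\sigma)$ consist of the sites that come after, and are linked to, all sites of $\sigma$. In particular, $U(\emptyset)$ contains every site. Scanning the outgoing links of the members of $U(\sigma)$ finds all links inside $U(\sigma)$, and hence every set $U(\sigma\cup\{q\})$ with $q\in U(\sigma)$. We charge the scan at $u$ to the clique $\sigma\cup\{u\}$, whose maximum is $u$. Running this procedure on the known links, which include all those with an end in $R_t$, proves the second claim.

For the first claim, let $C_j$ be the number of cliques of $v$ of size $j$, and let $W_j$ be their contribution to $W$. The scan shows that $C_{j+1}=O(k\log n)\,W_j$ for a good order. For $j\le J+2$, the other orders contribute at most $b^{J+3}2^{-\Omega(\log^2n)}\le1$ to $\mathbb E[C_{j+1}]$. So
\[
 \mathbb E[C_{j+1}]\le O(k\log n)\,\mathbb E[W_j]+1.
\]
Next, fix a set $\sigma$ of $j-1$ positions with maximum $m$, where $m=0$ if $\sigma$ is empty. Condition on the sites in the first $m$ positions. This determines whether $\sigma$ is a clique, and which of the remaining sites belong to $U(\sigma)$. The position $u$ of each such site is uniform in $(m,b]$, so the expectation of $b/u$ is at most $1+\ln b$. Summing over $\sigma$ gives
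\[
 \mathbb E[W_j]\le(1+\ln b)\,\mathbb E[C_j].
\]
Since $C_1=b$, it follows that $\mathbb E[W_j]\le b(\log n)^{O(j)}$ for $j\le J+2$.
\end{proof}

For $r\le t\le b$ and a set $A$ of at most two sites outside $R_t$, define
\[
 \Phi_{t,r,A}=[r\text{ is the best site of }R_t]\cdot[\text{every site of }A\text{ beats }r].
\]
An \emph{anchor} for $v$ is a clique $a_v$ of $v$ with $r\in a_v\subseteq A\cup\{r\}$. Its \emph{list} is
\[
 \mathcal L_v=\{\sigma\subseteq R_t\setminus\{r\}:\ |\sigma|\le J\text{ and }\sigma\cup a_v\text{ is a clique of }v\}.
\]
Different sources and targets may use different anchors.

\begin{lemma}\label{lem:eval}
Let $S'\subseteq S$ and $X'\subseteq X$. Suppose each $v\in S'\cup X'$ is given with an anchor and its list, and that $L=\sum_v|\mathcal L_v|<n^3$. Then we can represent $\Phi_{t,r,A}$ on $S'\times X'$ in $\Oh(L)$ time.
\end{lemma}

\begin{proof}
Let $S_\sigma$ and $X_\sigma$ be the sources and targets whose lists contain $\sigma$. The sets that occur in some list form a tree with root $\emptyset$, in which the parent of $\sigma$ is obtained by deleting its smallest site. Give $\sigma$ the weight $\sum_\tau(|S_\tau|+|X_\tau|)$, where $\tau$ ranges over its subtree. Call the $K$ heaviest children of each node \emph{heavy}, or all of them if there are fewer than $K$.

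Let $\Pi_\sigma$ consist of the sites $q$ such that $\tau\cup\{q\}$ is a heavy child of $\tau$, for some $\tau$ on the path from the root to $\sigma$, ends included. We visit the root, and from a visited node $\sigma$ we visit every child $\sigma\cup\{q\}$ with $q\notin\Pi_\sigma$. Each step divides the weight by at least $K$. Since the root has weight $L<K^J$, every visited node satisfies $|\sigma|<J$ and $|\Pi_\sigma|\le KJ$.

Let $E_\sigma$ be the set of sites in $R_t\setminus\{r\}$ that are smaller than every site of $\sigma$. Define
\begin{align*}
 \Psi_\sigma&=[\text{every site of }A\cup\sigma\text{ beats }r]\cdot[r\text{ beats every site of }\Pi_\sigma],\\
 \Phi_\sigma&=\Psi_\sigma\cdot[r\text{ beats every site of }E_\sigma]
\end{align*}
on $S_\sigma\times X_\sigma$, and let both be zero elsewhere. As $\Pi_\emptyset\subseteq E_\emptyset$, the function we want is $\Phi_\emptyset$. We claim that, at each visited node,
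\begin{equation}\label{eq:ie}
 \Phi_\sigma=\Psi_\sigma-\sum_{\text{visited children }\tau\text{ of }\sigma}\Phi_\tau.
\end{equation}

Suppose $\Phi_\tau(s,x)=1$ for a visited child $\tau=\sigma\cup\{q\}$. Then $\Psi_\sigma(s,x)=1$ and $\Phi_\sigma(s,x)=0$, and $q$ is the smallest site of $E_\sigma$ that beats $r$. In particular, at most one child contributes at $(s,x)$.

Conversely, suppose $\Psi_\sigma(s,x)=1$ and $\Phi_\sigma(s,x)=0$. Let $q$ be the smallest site of $E_\sigma$ that beats $r$, and put $\tau=\sigma\cup\{q\}$. Then $q\notin\Pi_\sigma$. Take any $u\in A\cup\sigma\cup\{r\}$ and any site $w<\min(u,q)$. If $w\ne r$, then $r$ beats $w$, and hence so do $u$ and $q$. If $w=r$, then $u\ne r$, and again $u$ and $q$ beat $w$. Thus $u$ and $q$ are linked both for $s$ and for $x$. Since $|\tau|\le J$, the set $\tau$ belongs to both lists and is a visited child. Finally, $\Pi_\tau\subseteq\Pi_\sigma\cup E_\tau$, so $\Phi_\tau(s,x)=1$. This proves \eqref{eq:ie}.

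Expanding \eqref{eq:ie} gives $\Phi_\emptyset=\sum_\sigma(-1)^{|\sigma|}\Psi_\sigma$, summed over the visited nodes. We represent $\Psi_\sigma$ by applying Lemma~\ref{lem:few} to $\Pi_\sigma$ and then imposing at most $J+2$ comparisons. This takes $\Oh(|S_\sigma|+|X_\sigma|)$ time, for a total of $\Oh(L)$.
\end{proof}

\subsection{Finding the links}

It remains to compute the graphs $\Lambda(v,B)$. Testing every pair in a group would be too slow, so we use the pieces to produce candidates.

Fix a source $s$, a level $t$, a group $B$ of that level, and a site $r\in R_t$. For each target $x$, fix a shortest path from $r$ to $x$ and call its last vertex in $H$ the \emph{entry} of $x$. The entry lies in $N[Q]$ and does not depend on $s$. A site $p\in B$ \emph{touches} a piece $P$ of the out-tree of $r$ if $\Phi_{t,r,\{p\}}(s,x)=1$ for some target $x$ with entry in $P$. For such a target, \eqref{eq:mono} gives two \emph{witness vertices}, joined by a path with at most two edges:
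\begin{itemize}
\item the entry $u\in P$, at which $r$ is the best site of $R_t$;
\item the last vertex $w$ of a shortest path from $p$ to $x$, at which $p$ beats all of $R_t$.
\end{itemize}
Here and below, ``at $y$'' means at $(s,y)$.

\begin{lemma}\label{lem:wide}
Suppose the order is good. A piece with one vertex is touched by $O(k)$ sites of $B$. Given $j$ disjoint pieces, $O(jk)$ sites of $B$ touch at least $2\delta$ of them.
\end{lemma}

\begin{proof}
For a piece with one vertex, there are $O(1)$ choices of $w$. At each of them, at most $k$ sites of $B$ beat all of $R_t$. This proves the first claim.

For the second, ignore the untouched pieces. By \eqref{eq:mono}, $r$ is the best site of $R_t$ at the top vertex of each remaining piece, so at most $k$ sites of $B$ beat $r$ there. Set these sites aside; there are at most $jk$ of them. For every other site $p$ that touches at least $2\delta$ pieces, choose $2\delta$ of these pieces and witness vertices for each.

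Sample a set $B'\subseteq B$, taking each site with probability $1/k$. Call $p$ \emph{isolated} if $p\in B'$ and no other site of $B'$ beats all of $R_t$ at any chosen witness vertex of $p$. This has probability at least $k^{-1}(1-1/k)^{4\delta k}=\Omega(1/k)$. It therefore suffices to show that at most $j$ sites are isolated.

Consider the cells of $R_t\cup B'$. For each piece $P$, with its suppressed vertices restored, let $P^\circ$ be its intersection with the cell of $r$. By \eqref{eq:mono}, $P^\circ$ is connected or empty. Let $p$ be isolated, with witnesses $u\in P$ and $w$. Then $w$ lies in the cell of $p$. At $u$, the site $r$ beats every other site of $R_t\cup B'$, except possibly $p$. Hence the tree path from the top of $P$ to $u$ stays within the cells of $r$ and $p$. It starts in $P^\circ$, because $p$ was not set aside. Either this path enters the cell of $p$, or $u\in P^\circ$. In both cases, $P^\circ$ is close to the cell of $p$.

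The non-empty sets $P^\circ$ and the cells of the isolated sites are disjoint and connected. If $i$ sites are isolated, Lemma~\ref{lem:close} gives $2\delta i\le\delta(j+i)$, so $i\le j$.
\end{proof}

\begin{lemma}\label{lem:best}
There is an algorithm for \textsc{BestSite} that is correct whenever it stops within $n^2$ steps. If the order is good and $W\le n^{7/4}$, it stops in $\Oh(W)$ time.
\end{lemma}

\begin{proof}
We process the levels in increasing order. At level $t$, all links with an end in $R_t$ are known. Lemma~\ref{lem:cliques} therefore supplies the lists of all anchors $\{r,p\}$ with $r\le t<p$. For each group $B$, we perform three steps.

\emph{Step 1: prepare the tests.} For $r\in R_t$ and $p\in B$, take the sources and targets for which $r$ and $p$ are linked. The function $\Phi_{t,r,\{p\}}$ is zero outside their product. Represent it by Lemma~\ref{lem:eval}, with anchors $\{r,p\}$, skipping pairs $r,p$ that are linked for no terminal. In each block, sort the targets by the numbers of their entries in the out-tree of $r$. Sort the sources in the same way using the in-tree, and store prefix sums of their coefficients.

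Since pieces are intervals, we can now sum a row or column of $\Phi_{t,r,\{p\}}$ over a piece, using binary search in each block that meets this row or column. The sum is positive exactly when $p$ touches the piece. Making $n^{o(1)}$ tests for every row and column costs $n^{o(1)}$ times the size of the representation.

\emph{Step 2: generate candidates.} Fix a source $s$ and a site $r\in R_t$; targets are treated symmetrically. At the top of the hierarchy of pieces, the \emph{active} sites are those of $B$ that touch the whole tree. They are all linked to $r$. Test each site that is active at a piece $P$ against each child of $P$. Call the site \emph{wide} at $P$ if it touches at least $2\delta$ children, or if $P$ has no children. Otherwise, make it active at the children it touches.

Whenever $p$ is active and $q\ne p$ is wide at the same piece, record $(r,\{p,q\})$ as a \emph{candidate} of $s$, with anchor $\{r,p\}$. If a candidate is recorded more than once, keep one copy.

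A site is active at no more than $(2\delta)^{O(\sqrt{\log n})}=n^{o(1)}$ pieces, and is tested $O(K)$ times at each. For a good order, Lemma~\ref{lem:wide} allows $O(Kk)$ wide sites at a piece. Hence each anchor of $s$ serves $n^{o(1)}$ candidates.

\emph{Step 3: check the candidates.} For each candidate $(r,\{p,q\})$, let $S'$ and $X'$ be the sources and targets that recorded it. Apply Lemma~\ref{lem:eval} to $\Phi_{t,r,\{p,q\}}$ on $S'\times X'$, with the recorded anchors. Add the edge $pq$ to $\Lambda(v,B)$ whenever the row or column of $v$ has positive sum.

Every edge added is correct. Conversely, suppose $p,q\in B$ both beat all of $R_t$ at $(s,x)$, and let $r$ be the best site of $R_t$ there. In the search for $s$ and $r$, both $p$ and $q$ touch every piece that contains the entry of $x$. Both stay active along this chain of pieces until one becomes wide. Thus $s$ records $(r,\{p,q\})$, and by symmetry so does $x$. Step~3 then finds the edge for both of them.

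After the last level, all links are known. For each site $r$, we apply Lemma~\ref{lem:eval} to $\Phi_{b,r,\emptyset}$ on $S\times X$, with anchors $\{r\}$. This solves \textsc{BestSite}. We used goodness only to bound the time, and the condition $L<n^3$ of Lemma~\ref{lem:eval} holds in any run of at most $n^2$ steps.

Now suppose the order is good. Up to a factor $n^{o(1)}$, the work for a group $B$ is the total length of the lists of the anchors $\{r,p\}$ with $r\in R_t$ and $p\in B$. Each list element corresponds to a clique $\tau$ with maximum $p$. For a given $\tau$, there are at most $J+1$ choices of $r$, and at most $2b/p$ groups of the current level contain $p$. So each of the $O(\log n)$ levels costs $\Oh(W)$. The last stage uses each clique at most $J+1$ times, and also costs $\Oh(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
At a node $Q$, give each terminal with home in $Y_Q$ a label of its own. Label every other terminal with home in $Q$ by the child that contains its home. For two distinct terminals $s$ and $x$, there is exactly one node $Q$ at which both are present and their labels differ.

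A shortest path from $s$ to $x$ contains a site of this node. If either home lies in $Y_Q$, the path meets $N[Y_Q]$. Otherwise, the homes lie in different children $C$ and $C'$. The path runs from $N[C]$ to $N[C']$, so it meets $N(C)\subseteq Y_Q\cup N(Q)$. Thus the best site $r$ satisfies $d(s,x)=d(s,r)+d(r,x)$.

Solve \textsc{BestSite} at every node. Restrict the blocks to pairs with different labels, by applying Lemma~\ref{lem:bentley} to the two strict comparisons between labels. Give the blocks of site $r$ the offsets $\alpha(s)=d(s,r)$ and $\beta(x)=d(r,x)$. At any pair, the coefficients sum to $1$ for the best site and to $0$ for each other site. This proves \eqref{eq:decomp}.

By Lemma~\ref{lem:cliques}, the expected sum of $W$ over all nodes is $\Oh(n^{3/2})$. With probability at least $1/2$, this sum is at most four times its expectation, all orders are good, and shortest paths are unique. The run then takes $\Oh(n^{3/2})$ time. We restart whenever this time bound is exceeded, or the construction in Lemma~\ref{lem:trees} fails to give trees covering $N[Q]$. The computed distances do not depend on uniqueness, and Step~2 is correct for any hierarchy of pieces. Hence every completed run is correct.
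\end{proof}

\section{Minor-free graphs}\label{sec:general}

\subsection{Reducing the degree}

Splitting vertices of large degree can create large clique minors. We use the structure theorem to decide which vertices may be split, and how.

An \emph{adhesion set} of a tree decomposition is the intersection of two adjacent bags. The \emph{torso} of a bag is the graph it induces, with each of its adhesion sets completed to a clique. An \emph{almost embedding} of a graph consists of a set $A$ of \emph{apices} and a cover of the rest of the graph by a \emph{base} and some pairwise disjoint \emph{vortices}. The base is embedded in a surface. Each vortex has its own closed disc, and these discs are disjoint. The disc meets the drawing exactly in the vertices $w_1,\dots,w_m$ shared by the vortex and the base, which lie on its boundary in this order. The vortex has a path decomposition $B_1,\dots,B_m$ with $w_i\in B_i$. The \emph{parameters} are $|A|$, the Euler genus, the number of vortices and the size of their bags.

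\begin{theorem}[Hajiaghayi and JafariRaviz {\cite[Theorem 2.1]{HJ}}]\label{thm:hj}
For fixed $h$, a tree decomposition of a $K_h$-minor-free graph with the following properties can be found in $n^{1+o(1)}$ time. Its adhesion sets have bounded size. Each torso has bounded size or is supplied with an almost embedding with bounded parameters. The whole output has size $O(n)$.
\end{theorem}

We also use the fact that graphs with almost embeddings of bounded parameters exclude a fixed clique minor \cite{JW}.

\begin{lemma}\label{lem:split}
Let $F$ be a non-empty graph, given with an almost embedding that has bounded parameters and no apices. In linear time, one can construct a connected graph $H$ of bounded degree that excludes a fixed minor, and a map $\pi:V(H)\to V(F)$, such that
\begin{enumerate}
\item each set $\pi^{-1}(w)$ is connected and has a distinguished vertex $w^*$;
\item each non-empty clique $C$ of $F$ has a vertex $w$ with $C\subseteq\pi(N[w^*])$.
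\end{enumerate}
\end{lemma}

\begin{proof}
Since $F$ excludes a fixed minor, we can orient it acyclically with bounded out-degree. We replace each vertex $w$ by copies, which $\pi$ maps to $w$.

For a base vertex $w$, keep the outgoing base edges at one copy $w^*$. Around $w$, these edges and the incident vortex disc, if any, divide the incoming base edges into a bounded number of runs. Move each run onto a new path of copies attached to $w^*$, with one edge at each copy and in the same order. This preserves the embedding.

In each vortex, add to every bag $B_i$ the heads of the vortex edges whose tails lie in the original $B_i$. The bags still have bounded size. The bags containing a vertex still form an interval, because the ends of each edge already shared a bag. Create a copy $(u,i)$ for every $u$ in the enlarged $B_i$. Make the copies with index $i$, together with $w_i^*$, into a clique. Join $(u,i)$ to $(u,i+1)$ whenever both exist. If $u$ is not in the base, let $u^*=(u,i)$ for an original bag $B_i$ containing $u$.

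The new vortex has a path decomposition whose $i$-th bag consists of $w_i^*$ and the copies with indices $i$ and $i+1$. So the new graph is almost embedded with bounded parameters, and it has bounded degree. Join its components in a chain by bridges to obtain $H$. The copies of each vertex are connected, and $w^*$ is adjacent to a copy of every out-neighbour of $w$. For the second property, take the first vertex of $C$ in the acyclic orientation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prepare for single distance queries. Build the separator tree of $G$. At each node $Q$, run Dijkstra's algorithm in $G[Q]$ to and from every vertex of $Y_Q$. This takes $\Oh(n^{3/2})$ time. Now $d_G(u,v)$ is the minimum of $d_{G[Q]}(u,y)+d_{G[Q]}(y,v)$ over the nodes $Q$ containing $u$ and $v$ and the vertices $y\in Y_Q$. So a query takes $O(\sqrt n)$ time.

Apply Theorem~\ref{thm:hj}, and assign each vertex of $G$ to one bag containing it. Recursively split the decomposition tree at a centroid. When a bag $D$ is chosen as the centroid, let $T$ be the set of vertices assigned to the current subtree. Give each vertex assigned to $D$ a label of its own, and label every other vertex of $T$ by the branch at $D$ that contains its assigned bag. Any two distinct vertices are both present, with different labels, at exactly one centroid. We construct the blocks for these pairs there.

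Let $A$ be the set of apices of the torso of $D$, or all of $D$ if the torso has bounded size. Let $F$ be the torso with $A$ deleted, and obtain $H$ and $\pi$ from Lemma~\ref{lem:split}. If $F$ is empty, let $H$ be a single vertex with an arbitrary image in $G$. Give each arc $yy'$ of $H$ the length $d_G(\pi(y),\pi(y'))$.

We make $T$ the terminals of a network on $H$. If $s$ is assigned to $D$, let $C_s=\{s\}\setminus A$. Otherwise, let $C_s$ be the adhesion set between $D$ and the branch of $s$, with $A$ removed. This is a clique of $F$, so we can choose a home $y$ for $s$ with $C_s\subseteq\pi(N[y])$. For $z\in N[y]$, give the arcs between $s$ and $z$ the lengths $d_G(s,\pi(z))$ and $d_G(\pi(z),s)$. If $d$ is the distance in this network and $s,x$ have different labels, we claim that
\begin{equation}\label{eq:apex}
 d_G(s,x)=\min\Bigl(d(s,x),\ \min_{a\in A}\bigl(d_G(s,a)+d_G(a,x)\bigr)\Bigr).
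\end{equation}

Every length in the network is a distance in $G$, so no term on the right is smaller than $d_G(s,x)$. Take a shortest path from $s$ to $x$ in $G$. If it meets $A$, then equality holds. Otherwise, list its vertices in $D$; there is at least one, because the labels differ. The first lies in $C_s$, the last lies in $C_x$, and consecutive ones are adjacent in $F$. By Lemma~\ref{lem:split}, every edge of $F$ is the image of an edge of $H$, and the copies of a vertex are joined by paths of length zero. Hence the path lifts to a walk of the same length in the network. This proves \eqref{eq:apex}.

Apply Theorem~\ref{thm:network} to the network, and restrict the blocks to pairs with different labels. Split each block according to which of the $|A|+1$ values
\[
 \alpha(s)+\beta(x),\qquad d_G(s,a)+d_G(a,x)\quad(a\in A)
\]
is smallest, resolving equality in a fixed order. Each case is described by $O(1)$ comparisons, so Lemma~\ref{lem:bentley} applies. The resulting blocks keep their coefficients and take the offsets of the smallest value. For a fixed pair, let $\mu$ be the inner minimum in \eqref{eq:apex}. Applying \eqref{eq:decomp} for $d$ to the function $z\mapsto g(\min(z,\mu))$ gives \eqref{eq:decomp} for $d_G$ with the new blocks.

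Each bag is a centroid once, and each vertex is a terminal in $O(\log n)$ networks. Thus every network has size $O(n)$, and their total size is $O(n\log n)$. We make $O(n\log n)$ distance queries, and both the expected time and the total size are $\Oh(n^{3/2})$.
\end{proof}

\subsection{Summing and counting}

Let $M$ be one more than the sum of the arc lengths of $G$. Connect the components of the underlying graph by bridges, and give every missing direction of an edge the length $M$. We may assume $h\ge3$, so the graph is still $K_h$-minor-free. It is now strongly connected. The distances that were finite are unchanged and less than $M$, while all others are at least $M$. Compute a decomposition by Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Use \eqref{eq:decomp} with $g(z)=z$ or $g(z)=1/z$ for $0<z<M$, and $g(z)=0$ elsewhere. By Lemma~\ref{lem:bentley}, we can restrict the blocks to the pairs with $0<\alpha(s)+\beta(x)<M$. A resulting block $S\times X$ contributes
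\[
 c(s)\Bigl(|X|\,\alpha(s)+\sum_{x\in X}\beta(x)\Bigr)
\]
to the first sum at $s\in S$. For the second sum, we evaluate a rational function, as Cabello \cite{Cab22} does. With $P(z)=\prod_{x\in X}(z+\beta(x))$, the contribution is
\[
 c(s)\sum_{x\in X}\frac1{\alpha(s)+\beta(x)}=c(s)\,\frac{P'(\alpha(s))}{P(\alpha(s))},
\]
and the denominator is positive. Fast polynomial multiplication and multipoint evaluation \cite{GG} give these values for all $s\in S$ in $\Oh(|S|+|X|)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Sort the values $\beta(x)$ in every block. For each $s\in S$, binary search counts the $x\in X$ with $\alpha(s)+\beta(x)\le\rho_s$. Multiply by $c(s)$ and sum over the blocks. By \eqref{eq:decomp}, this counts the vertices other than $s$ within distance $\rho_s$, for all $s$, in $\Oh(n^{3/2})$ time. To exclude vertices that were unreachable, also require $\alpha(s)+\beta(x)<M$.

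For selection, consider the multiset of values $\alpha(s)+\beta(x)$ over the blocks in which $s$ is a source. It has polynomial size. Taking $g$ in \eqref{eq:decomp} to be the indicator of one value shows that it contains the distance from $s$ to every other vertex. Maintain an interval $(l_s,u_s]$ containing the answer, initially unbounded. In each round, use the sorted lists to draw, for each $s$, a uniformly random element of its multiset strictly between $l_s$ and $u_s$. Count the distances up to this value, and replace the appropriate end of the interval.

A round takes $\Oh(n^{3/2})$ time, and removes at least a quarter of the remaining elements for each $s$ in expectation. After $O(\log n)$ expected rounds, none remain and each answer is $u_s$. An answer of at least $M$ is reported as $\infty$. To select among all pairs, use one interval and the union of the multisets.
\end{proof}

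\section{Conclusion}

We have shown that distances in every proper minor-closed class can be summed, counted and selected in $n^{3/2+o(1)}$ expected time, with directed edges and non-negative real lengths. The structure theorem is used only to reduce the degree. It is not needed when the input has bounded degree, or comes with an embedding in a fixed surface. A way of finding the links directly in graphs of large degree would remove it altogether, along with its large constants. We also do not know whether the algorithm can be made deterministic.

A decomposition gives a distance labelling, in which each vertex stores its blocks, offsets and coefficients. Weighted planar graphs already require labels of $\Omega(\sqrt n)$ bits \cite{GPPR}. This is not a lower bound on the time needed for any one statistic, but it suggests that an exponent below $3/2$ would require a different representation of the distances.

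\end{document}
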